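\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,url}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\K{{\mathbb K}}
\def\F{{\mathbb F}}
\def\cH{{\mathcal H}}
\def\bH{{\mathbf H}}
\def\bZ{{\mathbf Z}}
\def\p{{\mathfrak p}}
\def\ii{{\mathrm i}}
\def\eu{{\mathbf{eu}}}
\def\wX{{\widetilde X}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cyc}{cyc}

\title{The Martino conjecture for all complex reflection groups and the Gordon--Martino conjecture}
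\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Martino's conjecture that every Calogero--Moser family of a complex reflection group is a union of Rouquier families. We use it to complete the proof of the Gordon--Martino conjecture that the Calogero--Moser families of a finite Coxeter group are its Lusztig families.
\end{abstract}

\section{Introduction}

The irreducible characters of a Weyl group are divided into families. These were introduced by Lusztig \cite{Lu}. They correspond to the two-sided Kazhdan--Lusztig cells, and they govern the classification of the unipotent characters of finite reductive groups. The Spetses programme \cite{BMM} asks for the same structures when the Weyl group is replaced by a complex reflection group $W$. No Kazhdan--Lusztig theory is available there, and two substitutes for Lusztig's families have been proposed.

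The first comes from the Hecke algebra of $W$, defined by Brou\'e, Malle and Rouquier \cite{BMR}. Its study rests on the freeness conjecture and on the symmetrising trace conjecture. The latter was proved group by group, for instance for $G_{13}$ by Boura, Chavli and Chlouveraki \cite{BCC}, and it has recently been settled in general by Chavli, Chlouveraki, Pfeiffer and Psaromiligkos \cite{CCPP}. One of the main purposes of the trace is to control the blocks of the Hecke algebra over the Rouquier ring. These blocks are the \emph{Rouquier families} \cite{Ro, MaRo, Chl}.

The second comes from the rational Cherednik algebra of $W$ at $t=0$ \cite{EG}. The blocks of its restricted quotient are the \emph{Calogero--Moser families} \cite{Go}. They are the starting point of the theory of cells for complex reflection groups of Bonnaf\'e and Rouquier \cite{BoRo}.

Gordon and Martino \cite{GoMa} conjectured that, for a finite Coxeter group, the Calogero--Moser families are the Lusztig families. Martino \cite{Mar} conjectured that, for any $W$, each Calogero--Moser family is a union of Rouquier families. Both conjectures have been verified in many cases, by determining the two partitions separately and comparing them. To our knowledge, no general reason for the agreement was known, and both were open for $E_7$ and $E_8$. The difficulty is that Rouquier families are produced by congruences modulo primes, whereas the Calogero--Moser space is a complex variety in which no prime is visible.

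In this article, we prove both conjectures. The proof of Martino's conjecture treats all groups in the same way and gives a finer result. To each character of $W$ one associates the joint spectrum of its Gaudin operators, which is a cycle in the Calogero--Moser space. We show that these cycles decompose according to the decomposition matrix of the Hecke algebra modulo any prime.

The method is as follows. A module for the Hecke algebra over a $p$-adic field gives rise to an equivariant pluriharmonic map to a Bruhat--Tits building. The differential of this map is a multivalued holomorphic $1$-form, and so it defines a \emph{complex} cycle in a cotangent bundle. We prove that the Hecke relations force this cycle to lie in the zero fibre of the Calogero--Moser integrable system, which leaves finitely many possibilities for it. We then move the absolute value continuously from characteristic $0$ to characteristic $p$, and the cycle cannot change. In characteristic $0$ we identify it with the Gaudin spectrum by means of the Knizhnik--Zamolodchikov connection.

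Several ideas are borrowed. Harmonic maps to buildings are due to Gromov and Schoen \cite{GS}, and the associated spectral covers go back to Katzarkov \cite{Ka}. The existence theorem on quasi-projective varieties, which is our main external input, is due to Brotbek, Daskalopoulos, Deng and Mese \cite{BDDM}. The passage from a connection with a large parameter to a building, and the use of paths along which the sheets stay ordered, follow Katzarkov, Noll, Pandit and Simpson \cite{KNPS}. The role of Gaudin operators in the theory of cells was found by Bonnaf\'e and Rouquier \cite{BoRo}.

\section{Preliminaries}

\subsection{Complex reflection groups and braid groups}
Let $W\subset \mathrm{GL}(V)$ be a complex reflection group, with field of definition $K$ and set of reflecting hyperplanes $\mathcal A$. For $H\in\mathcal A$, let $\alpha_H$ be a linear form with kernel $H$. Let $W_H$ be the pointwise stabiliser of $H$, of order $e_H$, and let $s_H$ be its generator with determinant $\zeta_H:=\exp(2\pi\ii/e_H)$. Let $y_H$ be the $\zeta_H$-eigenvector of $s_H$ with $\alpha_H(y_H)=1$. For $j\in\Z/e_H\Z$, let $\varepsilon_{H,j}\in\C W_H$ be the primitive idempotent on which $s_H$ acts by $\zeta_H^j$. For $\chi\in\Irr(W)$, let $E_\chi$ be a representation affording $\chi$.

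Set $X:=V\setminus\bigcup_{H\in\mathcal A}H$, and let $\wX$ be its universal cover. The braid group $B=\pi_1(X/W)$ acts on $\wX$. We write $b\mapsto\bar b$ for the map $B\to W$, whose kernel is the pure braid group $P$.

We fix a $W$-invariant family $k=(k_{H,j})$ of integers, all divisible by the number of roots of unity in $K$. Rational parameters are brought to this form by rescaling, which affects neither of the partitions defined below. We set
$$a_H:=e_H\sum_j k_{H,j}\,\varepsilon_{H,j},\qquad \omega:=\sum_{H\in\mathcal A}a_H\,\frac{d\alpha_H}{\alpha_H}.$$

\subsection{Hecke algebras}\label{hecke}
Let $A:=\Z_K[q,q^{-1}]$. The \emph{cyclotomic Hecke algebra} $\cH$ is the quotient of $AB$ by the relations
$$\prod_j\bigl({\bf s}-\zeta_H^j\,q^{k_{H,j}}\bigr)=0,$$
where ${\bf s}$ runs over the braided reflections associated to $s_H$. We use the following facts.
\begin{itemize}
\item The algebra $\cH$ is free of rank $|W|$ over $A$, and it has a canonical symmetrising trace $\tau$ (see \cite{CCPP} and the references there).
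\item The algebra $K(q)\cH$ is split semisimple \cite{Mal}. The specialisation $q\mapsto1$ labels its simple modules $M_\chi$ by $\Irr(W)$.
\item We have $\tau=\sum_\chi \mathrm{tr}_{M_\chi}/S_\chi$, and each Schur element $S_\chi$ is the product of an element of $\Z_K$, a power of $q$ and $K$-cyclotomic polynomials \cite[Chapter 4]{Chl}.
\end{itemize}
Since $A$ is integrally closed, the characteristic polynomial $P_{\chi,b}$ of $b\in B$ on $M_\chi$ has coefficients in $A$.

The \emph{Rouquier ring} is $\mathcal R:=A[(q^n-1)^{-1}\mid n\geq1]$. The \emph{Rouquier families} are the subsets of $\Irr(W)$ given by the blocks of $\mathcal R\cH$.

Let $\p$ be a maximal ideal of $\Z_K$, and let $\F$ be an algebraic closure of $(\Z_K/\p)(q)$. For a simple $\F\cH$-module $L$, the \emph{decomposition number} $d_{\chi,L}$ is the multiplicity of $L$ in the reduction of an $A_{\p A}\cH$-lattice of $M_\chi$.

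\subsection{Cherednik algebras}
We identify $T^*X$ with $X\times V^*$, and we view $y\in V$ as the function $(x,\xi)\mapsto\xi(y)$. In $\mathcal D:=\C[T^*X]\rtimes W$ we have the commuting Dunkl elements
$$D_y:=y-\sum_{H\in\mathcal A}\frac{\alpha_H(y)}{\alpha_H}\,a_H\qquad(y\in V).$$
The \emph{rational Cherednik algebra} $\bH$ at $t=0$ is the subalgebra generated by $\C[V]$, $W$ and the $D_y$. The facts in this subsection can be found in \cite{EG, Go, BoRo}.

We have $\bH\cong\C[V]\otimes\C W\otimes S(V)$, and $\mathcal D$ is the localisation of $\bH$ over $X$. The centre $\bZ$ of $\bH$ is contained in $\C[T^*X]^W$. It contains $\C[V]^W$ and the \emph{Calogero--Moser Hamiltonians} $f(D)$, for $f\in S(V)^W$, and it is finite over the algebra that they generate. All these algebras are graded, with $V^*$ in degree $1$ and $V$ in degree $-1$.

Let $\Delta(\chi)=\C[V]\otimes E_\chi$ be the Verma module, in which the $D_y$ kill $1\otimes E_\chi$. Its quotient by the positive degree part of $\C[V]^W$ is supported at a single point $z_\chi\in\Spec\bZ$. The \emph{Calogero--Moser families} are the fibres of $\chi\mapsto z_\chi$.

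\subsection{Gaudin operators}
On the $\mathcal D$-module $\C[X]\otimes E_\chi$, the function $y$ acts above $x\in X$ by the \emph{Gaudin operator} $\omega_x(y)$. Let $\Sigma_\chi$ be the support of this module in $T^*X$, counted with multiplicities. Its fibre above $x$ is the multiset of joint eigenvalues of the commuting operators $\omega_x(y)$ on $E_\chi$. Let $\Lambda$ be the union of the supports of all the $\Sigma_\chi$.

\begin{lem}\label{gaudin}
{\rm (i)} If the supports of $\Sigma_\chi$ and $\Sigma_{\chi'}$ meet, then $z_\chi=z_{\chi'}$.

{\rm (ii)} If $f(D)$ vanishes at $(x,\xi)$ for every homogeneous $f\in S(V)^W$ of positive degree, then $(x,\xi)\in\Lambda$.
\end{lem}

\begin{proof}
(i) The intersection of the supports of $\Delta(\chi)$ and $\Delta(\chi')$ in $\Spec\bZ$ is non-empty, closed, $\C^\times$-stable and finite over $V/W$. It therefore has a point above $0$, and this point is both $z_\chi$ and $z_{\chi'}$.

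(ii) The $D_y$ act nilpotently on the $\mathcal D$-module induced from the point $(x,\xi)$, so their common kernel contains some $E_\chi$. This module then receives a non-zero map from $\C[X]\otimes E_\chi$.
\end{proof}

The next lemma is proved in the Appendix.

\begin{lem}\label{bounded}
Let $v\in H$ lie on no other reflecting hyperplane. Let $(x,\xi)\in T^*X$ vary with $x\to v$, and set $t:=\alpha_H(x)$ and $\eta:=t\,\xi(y_H)/e_H$. If $\xi|_H$ and $t^{-e_H}\prod_j(\eta-k_{H,j})$ remain bounded, then so does $f(D)(x,\xi)$, for every $f\in S(V)^W$.
\end{lem}

\subsection{Norms}
A \emph{valued field} is a field $\K$ with a non-archimedean absolute value. Finitely many extensions of a valued field can always be embedded in a common algebraically closed one. Let $M$ be a $\K$-vector space of dimension $N$. A \emph{norm} on $M$ is a function of the form
$$\nu\Bigl(\sum c_im_i\Bigr)=\max|c_i|\,\nu(m_i),\qquad \nu(m_i)>0,$$
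for some basis $(m_i)$, which is then called \emph{orthogonal}. Norms pass to subspaces, quotients, exterior powers and extensions of scalars.

Any two norms $\nu,\nu'$ have a common orthogonal basis; see \cite{BoEr} for these facts. Their \emph{relative position} $\delta(\nu,\nu')=(\delta_1\geq\dots\geq\delta_N)$ is the list of the numbers $\log(\nu'(m_i)/\nu(m_i))$. We have
\begin{equation}\label{minmax}
\delta_r=\max_{\dim M'=r}\ \min_{0\neq m\in M'}\log\frac{\nu'(m)}{\nu(m)},\qquad
\delta_1+\dots+\delta_r=\max_{0\neq m\in\bigwedge^rM}\log\frac{\nu'(m)}{\nu(m)}.
\end{equation}
The Euclidean length of $\delta$ is a metric on the set of norms. For a local field, this metric space is the extended Bruhat--Tits building of $\mathrm{GL}(M)$, and an apartment consists of the norms with a given orthogonal basis. The following convexity property of apartments is well known; a proof is given in the Appendix.

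\begin{lem}\label{three}
Let $\lambda=\delta(\nu_-,\nu)$ and $\mu=\delta(\nu,\nu_+)$, and assume that $\delta(\nu_-,\nu_+)=\lambda+\mu$. Let $(m_i)$ be orthogonal for $\nu_-$ and $\nu_+$, with $\nu_+(m_i)=\exp(\lambda_i+\mu_i)\,\nu_-(m_i)$. Then $(m_i)$ is orthogonal for $\nu$, and $\nu(m_i)=\exp(\lambda_i)\,\nu_-(m_i)$.
\end{lem}

\section{Conjectures}

\subsection{The Martino conjecture}
The following was stated in \cite{Mar}.

\begin{conj}\label{martino}
Every Calogero--Moser family is a union of Rouquier families.
\end{conj}

We have attached $k_{H,j}$ to the character $\det^j$ of $W_H$ on both sides, so the change of parameter $k\mapsto k^\sharp$ of \cite{BoRo} is built into our notation. The conjecture has been treated for
\begin{itemize}
\item the groups of the infinite series, in \cite{Mar, Bel2};
\item a number of exceptional groups of small rank, by computer, in \cite{Th, BoTh}.
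\end{itemize}
The two partitions need not be equal: Thiel \cite{Th} showed that they differ for $G_{25}$, even at generic parameters.

\subsection{The Gordon--Martino conjecture}
If $W$ is real, then $k_{H,0}-k_{H,1}$ is a weight function, which we take to be non-negative. It defines a partition of $\Irr(W)$ into Lusztig families. The following was stated in \cite{GoMa}.

\begin{conj}\label{GM}
For a finite Coxeter group, the Calogero--Moser families are the Lusztig families.
\end{conj}

It suffices to consider irreducible groups. The conjecture is known, for all parameters, for
\begin{itemize}
\item the types $A_n$, $B_n$, $D_n$ and $I_2(m)$, by \cite{GoMa, Bel2, BeTh};
\item the types $H_3$ and $F_4$, by \cite{Th, BoTh}.
\end{itemize}
Partial results in type $E$ were obtained by Ciubotaru \cite{Ciu}.

\section{Results}

Our two main results are the following.

\begin{thm}\label{main}
The Martino conjecture holds for every complex reflection group and every parameter.
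\end{thm}

\begin{thm}\label{mainGM}
The Gordon--Martino conjecture holds in types $H_4$, $E_6$, $E_7$ and $E_8$. It therefore holds for all finite Coxeter groups.
\end{thm}

Both are deduced from a factorisation of the Gaudin spectrum.

\begin{thm}\label{factor}
Let $\p$ be a maximal ideal of $\Z_K$. To each simple $\F\cH$-module $L$ one can attach an effective cycle $\Sigma_L$, supported on $\Lambda$ and of degree $\dim L$ over $X$, in such a way that
$$\Sigma_\chi=\sum_L d_{\chi,L}\,\Sigma_L\qquad\text{for all }\chi\in\Irr(W).$$
\end{thm}

For example, take $W$ of type $B_2$ with equal parameters. Modulo $2$, the two-dimensional module has as composition factors the two linear characters that distinguish the two classes of reflections. Accordingly, the eigenvalues of $\sum_H s_H\,d\alpha_H/\alpha_H$ on the reflection representation are the rational forms $\pm\, d\log\bigl(x_1x_2/(x_1^2-x_2^2)\bigr)$, which are its values on these two characters.

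\subsection{Proof of the factorisation theorem}

\subsubsection{First step: The cycle of a representation}
Consider a $W$-invariant effective algebraic cycle $\Sigma$ on $T^*X$ whose components are finite and surjective over $X$, of total degree $N$. Let $X_\Sigma\subset X$ be the dense open set over which its support is an unramified covering, and let $\wX_\Sigma\subset\wX$ be its preimage. Locally on $X_\Sigma$, the cycle is the sum of the graphs of holomorphic $1$-forms $\theta_1,\dots,\theta_N$, called its \emph{sheets}. We say that $\Sigma$ is a \emph{spectral cycle} if the following hold.
\begin{enumerate}
\item[(C1)] The sheets are closed.
\item[(C2)] Near a general point of a component of $\mathbb P(V\oplus\C)\setminus X$, given by $t=0$ in local coordinates $(t,z)$, each sheet has the form $\eta\,dt/t+\sum_l\eta^{(l)}dz_l$. Here $\eta$ and the $\eta^{(l)}$ are holomorphic functions of $z$ and of a root of $t$, and $\eta|_{t=0}$ is a real constant.
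\end{enumerate}

Each $\Sigma_\chi$ is a spectral cycle. Indeed, a sheet is proportional to $\mathrm{tr}(\Pi\omega)$, where $\Pi$ is the projector onto a generalised eigenspace. Its differential $\mathrm{tr}(d\Pi\wedge\omega)$ vanishes, because $\omega$ is block diagonal and $d\Pi$ has zero diagonal blocks. Condition (C2) holds because $\omega$ is logarithmic and its residues $a_H$ and $-\sum a_H$ are Hermitian.

Let $\Sigma$ be a spectral cycle of degree $N$, and write locally $f_i:=\frac1{2\pi}\im\int\theta_i$. Let $(\nu_x)_{x\in\wX}$ be a continuous family of norms on a space $M$ of dimension $N$. We say that it \emph{splits} over a connected open set $U$ if there is a basis $(m_i)$, orthogonal for all $\nu_x$ with $x\in U$, such that $\log\nu_x(m_i)-f_i(x)$ is constant on $U$.

For $x\in\wX_\Sigma$, choose a vector $y$ and a numbering of the sheets such that $df_1(y)\geq\dots\geq df_N(y)$ at $x$, with equality only between equal sheets. Call an oriented segment near $x$ \emph{monotone} if its direction satisfies the same condition at each of its points. Fix $x^\pm=x\pm\epsilon y$ and a small ball $U_x$ around $x$ such that $[x^-,x^+]$, $[x^-,x']$ and $[x',x^+]$ are monotone for all $x'\in U_x$. These choices depend only on $\Sigma$.

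\begin{lem}\label{uniform}
The following are equivalent.
\begin{enumerate}
\item[(i)] The family splits locally outside a closed set of Hausdorff codimension at least $2$.
\item[(ii)] For every monotone segment $[x',x'']$ and every $r$, the relative position $\delta=\delta(\nu_{x'},\nu_{x''})$ satisfies $\sum_{i\leq r}\delta_i\leq\sum_{i\leq r}(f_i(x'')-f_i(x'))$, with equality if $r=N$ or $\theta_r\neq\theta_{r+1}$.
\item[(iii)] The family splits over $U_x$ for every $x\in\wX_\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume (i). Almost all translates of a segment avoid the exceptional set, so by continuity we may assume that $[x',x'']$ does. The partial sums of $\delta$ are subadditive by \eqref{minmax}, which gives the inequalities.

Suppose that $r=N$ or $\theta_r\neq\theta_{r+1}$. Let $m$ be the wedge product of the first $r$ vectors of a splitting basis at $x'$. Along the segment, $\log\nu(m)-(f_1+\dots+f_r)$ is locally the maximum of a constant (possibly $-\infty$) and of strictly decreasing functions. It is constant near $x'$, so it stays constant. This proves (ii).

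Assume (ii). As $\delta$ is decreasing, we obtain $\delta_i=f_i(x'')-f_i(x')$ for all $i$. By Lemma \ref{three}, a common orthogonal basis for $\nu_{x^-}$ and $\nu_{x^+}$ splits the family over $U_x$. Finally, (iii) implies (i).
\end{proof}

Let now $M$ be a representation of $B$ over a valued field. A \emph{norm of type $\Sigma$} on $M$ is a continuous family that satisfies the conditions of Lemma \ref{uniform} and is equivariant, that is, $\nu_{bx}(bm)=\nu_x(m)$ for all $b\in B$. Such a family is locally Lipschitz, with constants depending only on $\Sigma$, since the sheets are locally bounded over $X$. Its type is preserved by extension of scalars.

\begin{lem}\label{additive}
Suppose that $M$ has a norm of type $\Sigma$.
\begin{enumerate}
\item[(i)] If $M_1\subset M$ is a subrepresentation, then the induced norms on $M_1$ and $M/M_1$ have types $\Sigma_1$ and $\Sigma_2$ with $\Sigma_1+\Sigma_2=\Sigma$.
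\item[(ii)] If $M$ also has a norm of type $\Sigma'$, then $\Sigma'=\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $r=\dim M_1$, let $m$ generate $\bigwedge^rM_1$, and set $g(x):=\log\nu_x(m)$. Over $U_x$, in a splitting basis, we have
$$g=\max_I\Bigl(\log|p_I|+\sum_{i\in I}\log\nu(m_i)\Bigr),$$
where the $p_I$ are the Pl\"ucker coordinates of $m$. Hence the continuous function $g$ is plurisubharmonic on $\wX_\Sigma$, and so on $\wX$.

The group $P$ changes $g$ by constants. Thus $g_0:=g-\sum c_H\arg\alpha_H$ descends to $X$ for suitable real numbers $c_H$. Restrict $g_0$ to a general affine line. By (C2), near a puncture with coordinate $t$, its radial derivative is $O(|t|^{\epsilon-1})$ for some $\epsilon>0$. So $g_0$ is bounded and subharmonic on the punctured line, and hence constant there. It follows that $g_0$ is constant and that $g$ is pluriharmonic.

By the maximum principle, a subset $I$ that attains the above maximum at one point of $U_x$ attains it on all of $U_x$. Then $M_1$ has a basis $m_i'=m_i+\sum_{j\notin I}c_{ij}m_j$, for $i\in I$, where $c_{ij}=\pm p_{(I\setminus i)\cup j}/p_I$. We have $\nu(c_{ij}m_j)\leq\nu(m_i)$ throughout $U_x$. So replacing $m_i$ by $m_i'$, for $i\in I$, gives another splitting basis. The induced norms therefore split over $U_x$, with sheets $(\theta_i)_{i\in I}$ and $(\theta_j)_{j\notin I}$.

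The multiplicities of the sheets can be read off from the relative position of the norms at the two ends of a monotone segment in $U_x$. They are therefore locally constant and $B$-invariant, and they define the required cycles.

(ii) Let $\nu,\nu'$ be the two norms, and let $c>0$. Apply (i) to the diagonal in $(M,\nu)\oplus(M,c\nu')$. We find that $\max(\nu,c\nu')$ has some type $\Sigma_c\leq\Sigma+\Sigma'$, and that it splits over a ball $U_x$ independent of $c$. There are finitely many possibilities for $\Sigma_c$, and they are distinguished by the relative position at two fixed points of $U_x$. This relative position is continuous in $c$, so $\Sigma_c$ is constant. It equals $\Sigma$ for small $c$ and $\Sigma'$ for large $c$.
\end{proof}

We write $\cyc(M)=\Sigma$ if $M$ has a norm of type $\Sigma$. If $\cyc(M)$ exists, then it is the sum of the cycles of the composition factors of $M$.

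We will also take limits. Fix a non-principal ultrafilter on the positive integers. Let $\K_n$ be valued fields, each containing an element of absolute value $\exp(-1)$. The bounded sequences in $\prod\K_n$, modulo those whose absolute value has ultralimit $0$, form a valued field $\K_\infty$. Let $M_n$ be representations of $B$ over $\K_n$ with norms of the same type $\Sigma$. The same construction gives a representation $M_\inf$, which we denote by $M_\infty$; by the uniform Lipschitz bound, it does not depend on the point of $\wX$ used to measure vectors. After rescaling their vectors, splitting bases over $U_x$ converge to a splitting basis. Therefore
\begin{equation}\label{limit}
\cyc(M_\infty)=\Sigma,
\end{equation}
and the characteristic polynomial of $b\in B$ on $M_\infty$ is the class of the sequence of its characteristic polynomials on the $M_n$.

\subsubsection{Second step: Representations over $p$-adic fields}
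We use the following result, which is \cite[Theorem A]{BDDM} together with the regularity theorem of \cite{GS}.

\begin{thm}\label{harmonic}
Let $Y$ be a smooth complex quasi-projective variety, and let $G$ be a connected semisimple group over a finite extension $\K$ of $\Q_p$. Let $\pi_1(Y)\to G(\K)$ have Zariski dense image. Then there is a locally Lipschitz equivariant map $u$ from the universal cover of $Y$ to the building of $G$ with the following properties.
\begin{enumerate}
\item[(a)] Outside a closed set of Hausdorff codimension at least $2$, $u$ is locally a pluriharmonic map into an apartment.
\item[(b)] Take a holomorphic map from the punctured unit disc to $Y$ without essential singularity, and let $\ell$ be the translation length of its monodromy. Then the energy of $u$ on $\{r<|t|<1/2\}$ is at most $\frac{\ell^2}{2\pi}\log\frac1r+O(1)$.
\end{enumerate}
\end{thm}

\begin{prop}\label{existence}
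Let $M$ be an absolutely irreducible representation of $B$ over a finite extension $\K$ of $\Q_p$. After a finite extension of $\K$, it has a norm of type $\Sigma$ for some spectral cycle $\Sigma$.
\end{prop}

\begin{proof}
Let $G$ be the identity component of the Zariski closure of the image of $B$. It is reductive, and we may assume that it is split. Let $B_0$ be the subgroup of $P$ that maps into $G$. It is normal of finite index in $B$, and $Y:=\wX/B_0$ is quasi-projective.

The extended building of $G$ is the product of the buildings of its simple adjoint factors and of a Euclidean space on which $B_0$ acts by translations. For the former we use Theorem \ref{harmonic}. For the latter we use integrals of logarithmic $1$-forms: by Hodge theory, every class in $H^1(Y,\R)$ is the imaginary part of such a form with real residues, and its integral satisfies (a) and (b).

By \cite{La}, the extended building of $G$ embeds equivariantly in the space of norms on $M$. The embedding is affine on apartments, and it is isometric for a suitable normalisation of the metrics on the factors. We obtain a $B_0$-equivariant family of norms on $M$ satisfying (a) and (b). The direct sum of its translates is a $B$-equivariant family on $M':=\Ind_{B_0}^BM$. This family satisfies (a), and it satisfies (b) for discs in $X$, since a finite cover of such a disc lifts to $Y$. As $M$ embeds in $M'$, by Lemma \ref{additive} it is enough to treat $M'$.

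By (a), the family splits locally, outside the exceptional set, with closed holomorphic forms $\theta_1,\dots,\theta_N$. Their symmetric functions are well defined and locally bounded, so they extend holomorphically to $X$. It remains to prove that they are rational and that (C2) holds.

Take coordinates $(t,z)$ at a smooth point of the boundary. For a fixed $z'$, consider the discs $t\mapsto(t,z+tz')$. For almost all $z$, the exceptional set has measure zero in the disc. If the $\theta_i$ restrict to $\eta_i\,dt/t$, then (b) reads
\begin{equation}\label{energy}
\frac1{4\pi^2}\int_r^{1/2}\!\!\int_0^{2\pi}\sum_i|\eta_i|^2\;d\arg t\;\frac{d|t|}{|t|}\ \leq\ \frac{\ell^2}{2\pi}\log\frac1r+O(1).
\end{equation}
By the mean value inequality, the symmetric functions of the $\eta_i$ grow at most like powers of $\log(1/|t|)$. They are thus holomorphic at $t=0$. Letting $z$ and $z'$ vary, we see that the symmetric functions of the $\theta_i$ are meromorphic along each boundary component. Hence they are rational.

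Near a general boundary point, each sheet now has a Puiseux expansion $\eta\,dt/t+\sum\eta^{(l)}dz_l$, and $\eta$ contains no negative power of $t$. The sheet is closed, so $t\,\partial_t\eta^{(l)}=\partial_{z_l}\eta$. Therefore $\eta^{(l)}$ contains no negative power either, and $\eta|_{t=0}$ is a constant.

Let $\rho_1,\dots,\rho_N$ be these constants. By \eqref{energy}, we have $\sum|\rho_i|^2\leq\ell^2$. On the other hand, $\ell$ is at most the length of the image of a small circle $|t|=r$, and this length tends to $(\sum(\re\rho_i)^2)^{1/2}$. So the $\rho_i$ are real.
\end{proof}

\subsubsection{Third step: The Hecke relations}

\begin{prop}\label{inLambda}
Let $\K$ be a valued field of characteristic $0$ which is an $A$-algebra with $|q|=\exp(-1)$. If a $\K\cH$-module $M$ has a norm of type $\Sigma$, then $\Sigma$ is supported on $\Lambda$.
\end{prop}

\begin{proof}
Fix $H\in\mathcal A$ and a general point $v\in H$, and write $e=e_H$, $\zeta=\zeta_H$ and $k_j=k_{H,j}$. Consider the points $v+ty_H$ with $t=\exp(w/e)$, where $w=\sigma+\ii\vartheta$ and $\sigma\ll0$. We lift this half-plane to $\wX_\Sigma$. The translation by $2\pi\ii$ is then induced by a braided reflection $T$.

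The sheets restrict to $\eta_i\,dw$, where $\eta_i=t\,\theta_i(y_H)/e$ is a convergent series in a root of $\exp(w)$, with real constant term $\rho_i$. Our aim is to prove that
\begin{equation}\label{aim}
\prod_j(\eta_i-k_j)=O(\exp\sigma)=O(|t|^e)\qquad\text{for all }i.
\end{equation}

For $0\neq m\in M$, set $\phi_m(w):=2\pi\log\nu_w(m)$. Locally, $\phi_m$ is the maximum of some functions of the form $\mathrm{const}+\im\int\eta_i\,dw$. Such a function has vertical slope $\re\eta_i$ and horizontal slope $\im\eta_i$. In particular, $\phi_m$ is subharmonic and piecewise analytic along lines, and \emph{its slope along a line can only jump upwards}.

\smallskip
\emph{Separating the residues.} For $\kappa\in\Z$, let $M_\kappa$ be the sum of the eigenspaces of $T$ for those eigenvalues $\zeta^jq^{k_j}$ with $k_j=\kappa$. Then $M=\bigoplus M_\kappa$. Shrink the half-plane so that each $|\eta_i-\rho_i|$ is less than a third of the distance between any two distinct elements of $\{\rho_i\}\cup\{k_j\}$.

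Let $0\neq m\in M_\kappa$. Along a vertical line, the slope of $\phi_m$ is close to one of the $\rho_i$, and this value is non-decreasing. Since $T^em=q^{e\kappa}m$, the function $\phi_m-\kappa\vartheta$ is periodic in $\vartheta$. So the value is constant and equal to $\kappa$. A term attaining the maximum that defines $\phi_m$ has a slope between the left and right derivatives of $\phi_m$. Hence only sheets with $\rho_i=\kappa$ attain this maximum.

Take a splitting basis $(m_i)$ near any point. By the above, the projection of $M_\kappa$ to the span of the $m_i$ with $\rho_i=\kappa$ preserves the norms. Comparing dimensions, we see that each $\rho_i$ is one of the $k_j$ and that these projections are bijective. Consequently:
\begin{itemize}
\item[$(*)$] for each $i$ and each point, there is an $m\in M_{\rho_i}$ such that $d\phi_m=\im(\eta_i\,dw)$ near that point.
\end{itemize}

\smallskip
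\emph{The rate of convergence.} Fix $\kappa$, and let $d$ be the number of $j$ with $k_j=\kappa$. For \eqref{aim}, it suffices to show that $\eta_i-\kappa=O(\exp(\sigma/d))$ whenever $\rho_i=\kappa$. Suppose that this fails. Then, for these $i$,
$$\eta_i-\kappa=\beta_i\exp(\alpha w)+o(\exp(\alpha\sigma)),\qquad\text{with }0<\alpha<1/d\ \text{ and }\ \beta:=\max|\beta_i|>0.$$

Choose $i$ and $\vartheta_0$ with $\im(\beta_i\exp(\ii\alpha\vartheta_0))=-\beta$. On the line $\vartheta=\vartheta_0$, the horizontal slopes of these sheets, divided by $\exp(\alpha\sigma)$, have limits which are at least $-\beta$. To the left of some $\sigma_0$, the slopes with limit $-\beta$ are smaller than all the others. Apply $(*)$ to $i$ and $\sigma_0+\ii\vartheta_0$. Moving to the left, the slope of the resulting $\phi_m$ can only jump downwards, so it remains among these smallest slopes.

Set $\psi:=\phi_m-\kappa\vartheta-c$, where $c$ is the constant for which $\psi\to0$ as $\sigma\to-\infty$. We have shown that
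$$|\nabla\psi|\leq(\beta+o(1))\exp(\alpha\sigma),\qquad \psi(\sigma+\ii\vartheta_0)=-\bigl(\beta/\alpha+o(1)\bigr)\exp(\alpha\sigma).$$
Along a sequence $R\to\infty$, the functions
$$w\longmapsto(\alpha/\beta)\exp(\alpha R)\,\psi(w-R+\ii\vartheta_0)$$
therefore converge locally uniformly on $\C$ to a subharmonic function $\Psi$.

The coordinate $u=\exp(\alpha w)$ identifies the strip $|\vartheta|<\pi/\alpha$ with $\C\setminus\R_{\leq0}$. In this coordinate, $|\nabla\Psi|\leq1$, and $\Psi(s)=-s$ for $s>0$. Thus $\Psi(u)\leq-s+|u-s|$ for all $s>0$. Letting $s\to\infty$ gives $\Psi(u)\leq-\re u$, with equality on the positive axis. By the maximum principle,
$$\Psi(w)=-\exp(\alpha\sigma)\cos(\alpha\vartheta)\qquad\text{for }|\vartheta|<\pi/\alpha.$$

The strip has width greater than $2\pi d$. Choose $\vartheta$ such that the numbers $\vartheta-2\pi l$, for $0\leq l\leq d$, lie in $(-\pi/\alpha,\pi/\alpha)$ and give distinct values of the cosine. Set $T_1:=q^{-\kappa}T$. By equivariance,
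$$2\pi\log\nu_w(T_1^lm)=c+\kappa\im w+\psi(w-2\pi\ii l).$$
Take $w=-R+\ii(\vartheta_0+\vartheta)$, with $R$ in our sequence. For large $R$, the norms of $m,T_1m,\dots,T_1^dm$ are pairwise distinct, and their ratios tend to $1$. Any fixed non-trivial linear combination of these vectors then has a unique term of largest norm for large $R$, so it is non-zero. But $T_1$ satisfies a polynomial of degree $d$ on $M_\kappa$. This contradiction proves \eqref{aim}.

\smallskip
\emph{The Hamiltonians vanish.} Let $f\in S(V)^W$ be homogeneous of positive degree, and let $r\geq1$. The function
$$F(x):=\sum_i f(D)(x,\theta_i(x))^r$$
is regular on $X$. By (C2), \eqref{aim} and Lemma \ref{bounded}, it has no pole along any reflecting hyperplane. So it is a polynomial. By (C2) at infinity, $\lambda\,\theta_i(\lambda x)$ is bounded as $\lambda\to\infty$, for general $x$. Since
$$f(D)(\lambda x,\xi)=\lambda^{-\deg f}f(D)(x,\lambda\xi),$$
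we get $F(\lambda x)\to0$, whence $F=0$. As $r$ is arbitrary, $f(D)$ vanishes on $\Sigma$. We conclude by Lemma \ref{gaudin}(ii).
\end{proof}

\subsubsection{Fourth step: The Knizhnik--Zamolodchikov connection}
Let $v_\p$ be the $\p$-adic valuation of $K$. For $s\in[0,\infty]$, we define a multiplicative seminorm on $A$ by
$$\Bigl|\sum_j c_jq^j\Bigr|_s:=\max_{c_j\neq0}\ \exp\bigl(-j-s\,v_\p(c_j)\bigr),$$
with the convention $\infty\cdot0=0$. It is continuous in $s$. For $s=0$ it is the $q$-adic absolute value in characteristic $0$. For $s=\infty$ it is the $q$-adic absolute value of the reduction modulo $\p$.

Fix $\chi\in\Irr(W)$. We say that a spectral cycle $\Sigma$ is \emph{realised at $s$} if there exist a valued field $\K$, a homomorphism $A\to\K$ inducing $|\cdot|_s$, and a representation $M$ of $B$ over $\K$, such that $\cyc(M)=\Sigma$ and each $b\in B$ has as characteristic polynomial the image of $P_{\chi,b}$.

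\begin{prop}\label{KZ}
The cycle $\Sigma_\chi$ is realised at $0$.
\end{prop}

\begin{proof}
For $h\in\C$, the group $B$ acts on the solutions $\psi:\wX\to E_\chi$ of $d\psi=-h\,\omega\psi$ by $(b\psi)(x)=\bar b\,\psi(b^{-1}x)$. This action factors through the specialisation of $\cH$ at $q=\exp(2\pi\ii h)$ \cite[\S4]{BMR}, and it is $E_\chi$ for $h=0$. By analytic continuation in $h$, its characteristic polynomials are the specialisations of the $P_{\chi,b}$.

Let $M_n$ be the space of solutions for $h=\ii n/2\pi$, so that $q=\exp(-n)$. Give $\C$ the absolute value $|\cdot|^{1/n}$, and measure $\psi\in M_n$ at $x$ by $\|\psi(x)\|^{1/n}$, where $\|\cdot\|$ is a $W$-invariant Hermitian norm. Form the ultralimit as in the first step. The field $\K_\infty$ is non-archimedean, and it induces $|\cdot|_0$ on $A$. Orthonormal bases converge to orthogonal bases. So we obtain an equivariant family of norms on $M_\infty$, which is locally Lipschitz by Gronwall's inequality. We check condition (ii) of Lemma \ref{uniform} for $\Sigma_\chi$.

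Fix a monotone segment and $\epsilon>0$. Along it, choose a smooth Hermitian metric on $E_\chi$ for which the generalised eigenspaces of $\omega$ are orthogonal and the nilpotent part of $\omega$ has norm less than $\epsilon$. This is possible at each point, and the condition on the metric of an eigenspace is open and convex, so a partition of unity applies. The change of metric has no effect in the limit. In an adapted orthonormal frame, the equation becomes
$$\psi'=n(\Theta+R_n)\psi,$$
where $\Theta$ is diagonal with $\re\Theta_{ii}=f_i'$, and $\|R_n\|\leq\epsilon$ for large $n$.

Consider the induced equation on $\bigwedge^rE_\chi$. The logarithm of the norm of any solution has derivative at most $n(f_1'+\dots+f_r'+O(\epsilon))$. By \eqref{minmax}, this gives the inequalities in (ii).

Suppose that $r=N$ or $\theta_r\neq\theta_{r+1}$. Write a solution as $(\psi_1,\psi_2)$, where $\psi_1$ is its coordinate on the wedge product of the first $r$ frame vectors. The real part of the corresponding diagonal entry exceeds all the others by a positive amount independent of $\epsilon$. For small $\epsilon$, the cone $\|\psi_2\|\leq|\psi_1|$ is therefore preserved. Inside this cone, $(\log|\psi_1|)'\geq n(f_1'+\dots+f_r'-O(\epsilon))$. Letting $n\to\infty$ and then $\epsilon\to0$ gives the equalities.
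\end{proof}

\subsubsection{Fifth step: Passing to characteristic $p$}
For a spectral cycle $\Sigma$, let $I_\Sigma\subset[0,\infty]$ be the set of points at which it is realised. These sets have three properties.

\emph{They are pairwise disjoint.} Take two realisations at $s$, and extend scalars to a common valued field over the field of fractions of $A/\ker|\cdot|_s$. By the Brauer--Nesbitt theorem, the two representations have the same composition factors. By Lemma \ref{additive}, they have the same cycle.

\emph{They are closed.} This follows from \eqref{limit} and the continuity of $s\mapsto|\cdot|_s$.

\emph{Every $s\in(0,\infty)$ lies in some $I_\Sigma$ with $\Sigma$ supported on $\Lambda$.} Choose $q_n\in\overline{K_\p}$ such that the rational numbers $v_\p(q_n)$ tend to $1/s$ and their denominators tend to infinity. Normalise the absolute value of $K_\p(q_n)$ by $|q_n|=\exp(-1)$. For $f\in A$ and large $n$, the terms of $f(q_n)$ have distinct valuations, so $|f(q_n)|\to|f|_s$.

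For all but finitely many $n$, the specialisation $M_n$ of $M_\chi$ at $q=q_n$ is defined and absolutely irreducible. By Propositions \ref{existence} and \ref{inLambda}, after a finite extension of scalars, $\cyc(M_n)$ exists and is supported on $\Lambda$. The variety $\Lambda$ has finitely many components, so it supports only finitely many effective cycles of degree $\chi(1)$. Along a subsequence, $\cyc(M_n)$ is thus a fixed cycle $\Sigma$, and $s\in I_\Sigma$ by \eqref{limit}.

It follows that finitely many disjoint closed sets $I_\Sigma$ cover $[0,\infty]$. By connectedness, one of them is the whole interval, and by Proposition \ref{KZ} it is $I_{\Sigma_\chi}$. Hence $\Sigma_\chi$ is realised at $\infty$.

We can choose one algebraically closed valued field, containing $\F$, over which this happens for all $\chi$. By the Brauer--Nesbitt theorem, the composition factors of the representation realising $\Sigma_\chi$ are the scalar extensions of the simple $\F\cH$-modules $L$, with multiplicities $d_{\chi,L}$. Every $L$ occurs for some $\chi$. By Lemma \ref{additive}, $\Sigma_L:=\cyc(L)$ exists and does not depend on $\chi$, and $\Sigma_\chi=\sum_Ld_{\chi,L}\Sigma_L$. This proves Theorem \ref{factor}. \qed

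\subsection{Proof of the Martino conjecture}\label{proofM}
Let $\mathcal F$ be a Calogero--Moser family, and let $e_{\mathcal F}$ be the corresponding central idempotent of $K(q)\cH$. We must show that $e_{\mathcal F}\in\mathcal R\cH$.

Fix $\p$. If $d_{\chi,L}$ and $d_{\chi',L}$ are both non-zero, then $\Sigma_\chi$ and $\Sigma_{\chi'}$ both contain the non-zero cycle $\Sigma_L$. By Lemma \ref{gaudin}(i), we have $z_\chi=z_{\chi'}$. So $\mathcal F$ is a union of blocks of $\widehat A\cH$, where $\widehat A$ is a complete discrete valuation ring that dominates $A_{\p A}$ and whose residue field splits $\cH$. Since $\widehat A\cap K(q)=A_{\p A}$, we obtain $e_{\mathcal F}\in A_{\p A}\cH$.

On the other hand, if $(h_i)$ and $(h_i^\vee)$ are dual bases of $\cH$ for $\tau$, then
$$e_{\mathcal F}=\sum_{\chi\in\mathcal F}\frac1{S_\chi}\sum_i\mathrm{tr}_{M_\chi}(h_i)\,h_i^\vee.$$
By the form of the Schur elements, the coordinates of $e_{\mathcal F}$ lie in $K\mathcal R$. Gauss's lemma gives
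\begin{equation}\label{gauss}
K\mathcal R\cap\bigcap_\p A_{\p A}=\mathcal R,
\end{equation}
and Theorem \ref{main} follows. \qed

\subsection{Proof of the Gordon--Martino conjecture}
Let $W$ be of type $H_4$, $E_6$, $E_7$ or $E_8$. There is only one class of reflections. The case $k_{H,0}=k_{H,1}$ is trivial, and otherwise we may shift and rescale the parameter of $\bH$ so that $a_H=s_H$. The Rouquier families are the Lusztig families \cite{Ro, MaRo}. So, by Theorem \ref{main}, we only have to show that no Calogero--Moser family contains two Lusztig families.

Let $(y_i)$ be a real orthonormal basis of $V$, with dual basis $(x_i)$. The elements
$$Q:=\sum_ix_i^2,\qquad \eu:=\sum_ix_iD_{y_i}+\sum_Hs_H,\qquad Q':=\sum_iD_{y_i}^2$$
are central. The value of $\eu$ at $z_\chi$ is $\epsilon_\chi:=\sum_H\chi(s_H)/\chi(1)$, which we call the \emph{Euler value}. In terms of Lusztig's $a$-function, it equals $a_{\chi\otimes\mathrm{sgn}}-a_\chi$ \cite[\S9.4]{GePf}.

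A point of $\Spec\bZ$ is \emph{cuspidal} if it is a symplectic leaf. Such a point is some $z_\chi$, and we then call the family of $\chi$ cuspidal. It is fixed by the automorphisms $x_i\mapsto x_i+cD_{y_i}$, for $c\in\C$, since they form the Hamiltonian flow of a multiple of $Q'$. They act by
\begin{equation}\label{flow}
Q\mapsto Q+2c\,\eu+c^2Q',\qquad \eu\mapsto\eu+c\,Q'.
\end{equation}
In particular, a cuspidal family has Euler value $0$.

We use two known facts.
\begin{enumerate}
\item[(F1)] Each Calogero--Moser family contains a unique character with minimal $b$-invariant \cite{BoRo}.
\item[(F2)] If $z$ is not cuspidal, then the fibre of $\bH$ at $z$ is a matrix algebra over the fibre of the Cherednik algebra of a proper parabolic subgroup at a cuspidal point \cite{Bel1}. So a non-cuspidal family has the same size as a cuspidal family of a proper parabolic subgroup, possibly the trivial one.
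\end{enumerate}

We also need a criterion for a point not to be cuspidal.

\begin{lem}\label{noncusp}
Assume that $-1\in W$. Let $W'$ be a proper parabolic subgroup, and let $E:=\Ind_{W'}^W\mathrm{sgn}$. If the kernel of $\sum_Hs_H$ on $E$ is irreducible, with character $\chi$, then $z_\chi$ is not cuspidal.
\end{lem}

\begin{proof}
Let $\lambda\in V^*$ be a real unit vector fixed by $W'$. Let $S(V)\rtimes W'$ act on $\C[u]$ through $D_y\mapsto u\lambda(y)$ and the sign character. Inducing, we obtain an $\bH[u]$-module $\C[V][u]\otimes E$. Let $\mathcal T\subset\Spec\bZ\times\C$ be its support. It contains $(z_\chi,0)$.

The module is free over $\C[V]^W[u]$, so every component of $\mathcal T$ dominates $V/W\times\C$. Moreover, $\mathcal T$ is contained in the subvariety defined by $f(D)=f(u\lambda)$ for all $f\in S(V)^W$, which is finite over $V/W\times\C$. So $\mathcal T$ is a union of components of this subvariety. Hence it is stable under the flow \eqref{flow}, and $Q'=u^2$ on it.

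Above a point $(x,u)$ with $x\in X$, the values of $\eu$ on $\mathcal T$ are the eigenvalues on $E$ of $\sum s_H+u\,J_x$, where $J_x$ multiplies $w\otimes1$ by $(w\lambda)(x)$. Let $\Pi$ be the projector onto the kernel of $\sum s_H$. The element $-1\in W$ anticommutes with $J_x$ and is a scalar on this kernel, so $\Pi J_x\Pi=0$. The eigenvalues close to $0$ are therefore $O(|u|^2\|x\|^2)$.

Thus, on $\mathcal T\cap\{u\neq0\}$, the function $\eu/u^2$ tends to $0$ at $(z_\chi,0)$. The flow at time $1$ adds $1$ to this function, so it cannot fix $z_\chi$.
\end{proof}

We now use the character tables \cite{Lu, GePf}. We name a Lusztig family by its special character $\phi_{d,b}$, which has the smallest $b$-invariant in the family. Tensoring with the sign character preserves both partitions and changes the sign of the Euler value, so we consider only non-negative values.

In type $H_4$, the Euler values $60,30,20,15,12,10,0$ separate the Lusztig families. In type $E$, all the coincidences are listed below, with the sizes of the families in brackets.
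$$\begin{array}{c|c|l}
W&\text{Euler value}&\text{Lusztig families}\\ \hline
E_6&6&\phi_{60,5}\ [1],\quad\phi_{24,6}\ [1]\\ \hline
E_7&15&\phi_{105,6}\ [1],\quad\phi_{168,6}\ [1],\quad\phi_{210,6}\ [1]\\
&3&\phi_{420,10}\ [3],\quad\phi_{210,10}\ [1],\quad\phi_{105,12}\ [1]\\ \hline
E_8&24&\phi_{1400,8}\ [5],\quad\phi_{525,12}\ [1]\\
&12&\phi_{4200,12}\ [3],\quad\phi_{2800,13}\ [3]\\
&8&\phi_{2835,14}\ [1],\quad\phi_{6075,14}\ [1]\\
&6&\phi_{4200,15}\ [1],\quad\phi_{5600,15}\ [3]\\
&0&\phi_{4480,16}\ [17],\quad\phi_{2100,20}\ [1]
\end{array}$$

Among the types $A_n$ with $n\geq1$ and $D_n$ with $4\leq n\leq7$, only $D_4$ has a cuspidal family, and its size is $3$ \cite{BeTh}. In types $E_6$ and $E_7$, the characters of Euler value $0$ form a single Lusztig family, of size $5$ and $2$ respectively. By (F2), the size of a non-cuspidal Calogero--Moser family therefore belongs to $\{1,3\}$ in type $E_6$, to $\{1,3,5\}$ in type $E_7$, and to $\{1,2,3,5\}$ in type $E_8$.

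In each row with non-zero Euler value, a union of two or more families either has a forbidden size or violates (F1).

For the last row, take $W'$ of type $D_5$. Its sign character has $a$-value $20$. So every constituent of $\Ind_{W'}^W\mathrm{sgn}$ has $a$-value at least $20$, and the special character $\phi_{2100,20}$, obtained by $j$-induction, occurs exactly once. The family of $\phi_{4480,16}$ has $a$-value $16$, so it does not occur. By Lemma \ref{noncusp}, the Calogero--Moser family of $\phi_{2100,20}$ is not cuspidal, and so it cannot have $18$ elements. This proves Theorem \ref{mainGM}. \qed

\subsection{Further results and remarks}
For an irreducible component $C$ of $\Lambda$, let $\gamma_{C,\chi}$ be the multiplicity of $C$ in $\Sigma_\chi$. The characters $\gamma_C:=\sum_\chi\gamma_{C,\chi}\,\chi$ are the \emph{Calogero--Moser cellular characters} of \cite{BoRo}. For a Weyl group, the characters of the Kazhdan--Lusztig left cells come from projective modules over the Rouquier ring \cite{Ro}. We obtain a counterpart of this for all complex reflection groups.

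\begin{cor}
For every $\p$, each Calogero--Moser cellular character $\gamma_C$ is the character of a projective $\widehat A\cH$-module, with $\widehat A$ as in \S\ref{proofM}. Moreover,
$$\sum_{\chi\in\Irr(W)}\frac{\gamma_{C,\chi}}{S_\chi}\in\mathcal R.$$
\end{cor}

\begin{proof}
Let $n_L\geq0$ be the multiplicity of $C$ in $\Sigma_L$. By Theorem \ref{factor}, we have $\gamma_C=\sum_Ln_L\sum_\chi d_{\chi,L}\,\chi$, and the inner sums are the characters of the projective indecomposable modules. The value of $\tau$ on a primitive idempotent attached to $L$ is $\sum_\chi d_{\chi,L}/S_\chi$, so this sum lies in $\widehat A$. We conclude by \eqref{gauss}.
\end{proof}

\begin{rem}\rm
The proofs of Theorems \ref{main} and \ref{factor} depend on the classification only through the properties of $\cH$ recalled in \S\ref{hecke}. The proof of Theorem \ref{mainGM} uses the character tables. Some argument specific to the group is unavoidable there, since the converse of Theorem \ref{main} fails for $G_{25}$. We do not address the finer conjecture of \cite{BoRo} that Calogero--Moser cells are Kazhdan--Lusztig cells.
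\end{rem}

\section{Appendix}

We give here the proofs of two elementary lemmas of Section 2.

\begin{proof}[Proof of Lemma \ref{bounded}]
Write $e=e_H$ and $k_j=k_{H,j}$. Let $M'$ be the module for $\C[T^*X]\rtimes W_H$ induced from the point $(x,\xi)$. It has dimension $e$, and $W_H$-invariant functions act on it by scalars. These include $\eta$, $t^e$ and the elements of $H\subset V$.

Choose a basis $(m_j)$ with $\varepsilon_{H,j}m_j=m_j$. Then $\alpha_Hm_{j+1}=t_jm_j$ for some scalars $t_j$. By rescaling the basis, the $t_j$ can be made to be any numbers with product $t^e$. The element $D':=y_H-\alpha_H^{-1}a_H=\alpha_H^{-1}(e\eta-a_H)$ acts by
$$D'm_j=e\,(\eta-k_j)\,t_j^{-1}\,m_{j+1}.$$
By hypothesis, $\eta$ is bounded and $\prod_j|\eta-k_j|=O(|t|^e)$. So, for a large constant $c$, we can choose the $t_j$ with $|\eta-k_j|/c\leq|t_j|\leq c$.

Then $D'$, the elements of $H$, and every polynomial on $V$ act on $M'$ by bounded matrices. The same holds for $\alpha_{H'}^{-1}$ when $H'\neq H$, because it is a polynomial divided by a $W_H$-invariant polynomial that does not vanish at $v$.

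Now consider the induced $\mathcal D$-module $\bigoplus_{w\in W/W_H}w\otimes M'$. We have $D_y(w\otimes m)=wD_{w^{-1}y}(1\otimes m)$. Each Dunkl element is a linear combination of $D'$, of an element of $H$, and of terms $w'\alpha_{H'}^{-1}$ with $w'\in W$ and $H'\neq H$. Hence the $D_y$ act by bounded matrices. So does $f(D)$, which acts by the scalar $f(D)(x,\xi)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{three}]
For a norm $\nu'$, set $\vol(\nu'):=\log\nu'(m_1\wedge\dots\wedge m_N)$. Two norms that are comparable and have the same volume are equal. Write $\vee$ for the pointwise maximum of norms, and set
$$d^+(\nu',\nu''):=\vol(\nu'\vee\nu'')-\vol(\nu')=\sum_j\max\bigl(\delta_j(\nu',\nu''),0\bigr).$$
By \eqref{minmax}, this does not increase when $\nu'$ increases.

Fix $i$, and set $\nu_1:=\exp(\lambda_i)\nu_-$ and $\nu_2:=\exp(-\mu_i)\nu_+$. Since $\lambda$ and $\mu$ are both decreasing, we have $d^+(\nu_1,\nu)+d^+(\nu,\nu_2)=d^+(\nu_1,\nu_2)$. Therefore
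$$\vol(\nu_1\vee\nu\vee\nu_2)-\vol(\nu_1)=d^+(\nu_1,\nu)+d^+(\nu_1\vee\nu,\nu_2)\leq d^+(\nu_1,\nu_2).$$
So $\nu_1\vee\nu\vee\nu_2=\nu_1\vee\nu_2$, and in particular $\nu(m_i)\leq\exp(\lambda_i)\nu_-(m_i)$.

This holds for all $i$. Thus $\nu$ is bounded above by the norm with orthogonal basis $(m_i)$ and values $\exp(\lambda_i)\nu_-(m_i)$. The two norms have the same volume, so they are equal.
\end{proof}

\end{document}
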